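\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}

\title[The Normal Operator and Fermi Acceleration]{Guillarmou's Normal Operator\\ and Fermi Acceleration on Anosov Manifolds}
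\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A particle on a closed Anosov manifold can be accelerated by a time-periodic metric, magnetic potential or electric potential, but the known accelerating orbits are special ones. In this paper, we determine what typical orbits do. We show that at high energy the rescaled speed converges to a power of a Bessel process, with diffusion coefficient given by Guillarmou's normal operator. In the three cases, most fast particles accelerate forever, with energy $t^{2+o(1)}$, $t^{2/3+o(1)}$ and $t^{2/5+o(1)}$, when the dimension is at least $2$, $4$ and $6$ respectively. In lower dimensions almost none do.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 2$ with Anosov geodesic flow. From the resolvent of this flow at zero, Guillarmou \cite{Gui17} built an operator $\Pi$ on $SM$ and the \emph{normal operators} $\Pi_m=\pi_{m*}\Pi\pi_m^*$ on symmetric $m$-tensors. These are the main tool in the local rigidity of the marked length spectrum \cite{GL19,GKL22}. The number $\br{\Pi_mf,f}$ is also the asymptotic variance of the integral of $f$ along a random geodesic. Mu\~noz-Thon and Richardson \cite{MR25} extended the construction to particles subject to a force, namely to magnetic and thermostat flows; see also \cite{BMR26}. Their work shows that the geodesic equation plays little role. What matters is the resolvent near zero, together with the position of the fibres of $SM\to M$ relative to the dynamics.

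In this paper, we consider forces that depend on time, and use the normal operator to decide whether Fermi acceleration is typical. Let $g_t$, $\alpha_t$ and $V_t$ be a metric, a $1$-form and a function on $M$, smooth in all variables and $1$-periodic in $t$. We assume throughout that each $g_t$ is Anosov. We study the Hamiltonian
\begin{equation}\label{eq:H}
H(t,x,p)=\tfrac12|p-\alpha_t(x)|^2_{g_t}+V_t(x).
\end{equation}
The question, which goes back to Fermi \cite{Fer49}, is whether $H\to\infty$ along orbits, along how many of them, and how fast.

For time-periodic potentials this is known as Mather's problem. Mather found accelerating orbits for generic systems on the $2$-torus, and his unpublished result was extended in \cite{BT99,DLS00,GdL17}. Gelfreich and Turaev \cite{GT08} constructed accelerating orbits for general slowly driven chaotic systems. All these orbits follow chains of periodic orbits, and the constructions give no lower bound on their measure.

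Typical orbits are described by the quantity $r$ defined, for large $H$, by
\begin{equation}\label{eq:r}
r^n=\int_M\big(2(H-V_t(y))\big)^{n/2}\,d\Vol_{g_t}(y).
\end{equation}
This is a multiple of the phase volume enclosed by the current energy level, and $r^2\asymp H$. By the averaging theorem of Anosov and Kasuga \cite{Ano60,Kas61}, it is an adiabatic invariant over bounded times. Ott \cite{Ott79} and Jarzynski \cite{Jar93} argued heuristically that it diffuses over long times. Loskutov, Ryabov and Akinshin \cite{LRA00} conjectured that chaos therefore implies acceleration. See \cite{Dol08} for a survey of these problems.

Power laws for random force fields were predicted in \cite{ABLP10}. They were proved for non-gradient random fields in dimension $\geq4$ by Dolgopyat and Koralov \cite{DK09}, and for a Markov chain model of random potentials in dimension $\geq6$ by Soret and De Bi\`evre \cite{SDB15}. The closest deterministic results concern the Galton board \cite{CD09} and weakly coupled geodesic flows \cite{DL11}. To our knowledge, it was open whether the accelerating orbits of \eqref{eq:H} have positive measure, even for a potential on a hyperbolic manifold.

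We say that the driving has \emph{order} $m=2$ if $g_t$ depends on $t$. It has order $m=1$ if $\alpha_t$ does and $g_t$ does not, and order $m=0$ otherwise. In these three cases we put $f_t=-\frac12\partial_tg_t$, $f_t=-\partial_t\alpha_t$ and $f_t=\partial_tV_t$ respectively. Define
\begin{equation}\label{eq:D}
\sigma(t)=\tfrac12\Vol(M,g_t)^{(5-2m)/n}\br{\Pi_m^{g_t}f_t,f_t},\qquad D=\int_0^1\sigma(t)\,dt,
\end{equation}
where the Liouville measure on $SM$ has mass one. Below, ``almost every'' refers to the Liouville measure on $T^*M$.

\begin{thm}\label{thm:main}
Suppose that the driving has order $m$ and that $D>0$. There is $E_0$ for which the following holds.
\begin{enumerate}[(a)]
\item If $n\leq5-2m$, then almost every orbit satisfies $\liminf_{t\to\infty}H\leq E_0$.
\item If $n>5-2m$, then almost every orbit satisfies either $\liminf_{t\to\infty}H\leq E_0$ or
\begin{equation}\label{eq:rate}
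\lim_{t\to\infty}\frac{\log H}{\log t}=\frac{2}{5-2m}.
\end{equation}
Moreover, for each $0<\kappa<n-5+2m$ there is $C$ with this property. A particle launched at any time from any point, with energy $E\geq E_0$ and in a uniformly random direction, satisfies \eqref{eq:rate} with probability at least $1-CE^{-\kappa/2}$.
\end{enumerate}
\end{thm}

The first alternative in (b) cannot be removed, since a potential well in a region where nothing depends on time traps an open set of orbits. No genericity or smallness is assumed. The known injectivity results for the normal operator make the condition $D>0$ explicit, and give the following.

\begin{cor}\label{cor:main}
Let $\mathcal E$ be the set of initial conditions for which $H\to\infty$.
\begin{enumerate}[(a)]
\item Let $g$ and $\alpha$ be independent of $t$, and suppose that $V_t(x)$ is not a function of $x$ plus a function of $t$. Then $\mathcal E$ has measure zero if $n\leq5$ and infinite measure if $n\geq6$.
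\item Let $g$ be independent of $t$, and suppose that $\partial_t\alpha_t$ is not exact for some $t$. Then $\mathcal E$ has measure zero if $n\leq3$ and infinite measure if $n\geq4$.
\item Let $n=2$, or let each $g_t$ be nonpositively curved. Suppose that for some $t$ the tensor $\partial_tg_t$ is not a constant multiple of $g_t$ plus a Lie derivative of $g_t$. Then $\mathcal E$ has infinite measure.
\end{enumerate}
\end{cor}

If $g$ is fixed and $\partial_t\alpha_t$ is always exact, a gauge transformation moves the time dependence of $\alpha_t$ into $V_t$. So (a) and (b) cover every system with a fixed Anosov metric that is not autonomous up to gauge.

The critical dimensions come from our second result, which proves the diffusion law of Ott and Jarzynski for \eqref{eq:H} and identifies its coefficient.

\begin{thm}\label{thm:diffusion}
Suppose that $D>0$, and let $0<u_-<1<u_+$. Launch a particle at time $t_0$ from any point, with $r=1/\eps$ and in a uniformly random direction. As $\eps\to0$, the process $t\mapsto\eps\,r(t_0+\eps^{2m-5}t)$, stopped on leaving $(u_-,u_+)$, converges in law to the diffusion $U$ started at $1$, stopped in the same way, with generator
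\[
D\,u^{1-n}\partial_u\big(u^{n+2m-4}\partial_u\big).
\]
\end{thm}

Up to a constant, $U^{(5-2m)/2}$ is a Bessel process of dimension $2n/(5-2m)$. It is transient exactly when $n>5-2m$.

Finally, we comment on the proof. Two of its ingredients also appear in \cite{MR25}. Transversality of the vertical bundle lets us follow a single fibre under the forced flow (Section~\ref{sec:pairs}). The resolvent near zero supplies all the mixing that we use. Standard pairs and the martingale method are due to Dolgopyat \cite{Dol05}, and Lemma~\ref{lem:smooth} is a form of the linear response estimates in \cite{Dol04,GL06}. Averaging over time in place of mixing follows \cite{BL07}. The main difficulty is that the drift of $r$ is much smaller than the deviation of the flow from a geodesic flow. In Section~\ref{sec:diffusion} we compute it by switching the perturbation off in several time windows. Section~\ref{sec:accel} then passes to infinite times with Lyapunov functions in the style of Lamperti \cite{Lam60}. We do not treat moving billiards, and in case (a) of Theorem~\ref{thm:main} we do not decide whether typical orbits are bounded.

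\section{Preliminaries}\label{sec:prelim}

\subsection{Anosov flows and transversality of the vertical}
An Anosov vector field $X$ on a closed manifold has a continuous invariant splitting $\R X\oplus E_s\oplus E_u$. Its flow contracts $E_s$ and expands $E_u$ exponentially, with constants that are uniform in compact families. For an Anosov geodesic flow, the fibres $S_xM$ are transverse to $\R X\oplus E_s$ \cite{Kli74}.

\subsection{Meromorphic extension of resolvents}
Let $X_t$, $t\in\T=\R/\mathbb Z$, be a smooth family of Anosov vector fields on a closed connected manifold $\cN$, preserving a smooth probability volume $\nu$. Write $\varphi_s^t$ for their flows. For real functions $a,b$ put
\[
c_{a,b}(s)=\int_\cN(a\circ\varphi^t_s)\,b\,d\nu,\qquad \hat c_{a,b}(\lambda)=\int_0^\infty e^{-\lambda s}c_{a,b}(s)\,ds .
\]

\begin{lemma}[\cite{FS11,BL07,GB20}]\label{lem:resolvent}
There are an integer $N\geq4$ and $\theta_0,C>0$, independent of $t$, such that the following holds. If $\int a\,d\nu=0$, then $\hat c_{a,b}$ extends holomorphically to the disc $|\lambda|<\theta_0$, where it is bounded by $C\|a\|_{C^N}\|b\|_{C^N}$.
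\end{lemma}

For fixed $t$, this is the meromorphic extension of the resolvent, whose residue at $0$ is the projection on constants by ergodicity. The uniformity in $t$ is the stability of the resolvent and of its poles under perturbation of the vector field; see also \cite{DGRS20}. Guillarmou's operator satisfies $\br{\Pi a,a}=2\hat c_{a,a}(0)$ when $a$ has mean zero, and $\Pi1=0$.

We will observe all flows at random times. Fix $s_0>0$, to be chosen in Section~\ref{sec:pairs}. Let $S,S_1,S_2,\dots$ be independent and uniform on $[s_0,2s_0]$, and put $\mathsf S_L=S_1+\dots+S_L$ and $\bar S=\E S$.

\begin{lemma}\label{lem:mixing}
There are $\theta_1,C>0$ such that, for all $t$ and $L$ and all $a$ of mean zero,
\begin{gather*}
|\E\,c_{a,b}(\mathsf S_L)|\leq Ce^{-\theta_1L}\|a\|_{C^N}\|b\|_{C^N},\\
\Big|\E\int_0^{\mathsf S_L}c_{a,a}(s)\,ds-\tfrac12\br{\Pi a,a}\Big|\leq Ce^{-\theta_1L}\|a\|_{C^N}^2 .
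\end{gather*}
\end{lemma}

\begin{proof}
We may assume that $b$ has mean zero. By the spectral theorem, $c_{a,b}(s)=\int e^{is\xi}d\mu(\xi)$, where $\mu$ has total variation at most $\|a\|_{L^2}\|b\|_{L^2}$. By Stone's formula, on $(-\theta_0,\theta_0)$ the measure $\mu$ has the holomorphic density
\[
\mu'(\xi)=\tfrac1{2\pi}\big(\hat c_{a,b}(i\xi)+\hat c_{b,a}(-i\xi)\big).
\]
Let $e(\xi)=\E e^{iS\xi}$. Let $\Gamma$ be the real line with $[-\theta_0/2,\theta_0/2]$ replaced by the upper semicircle. Then $\sup_\Gamma|e|<1$, and $\E\,c_{a,b}(\mathsf S_L)=\int_\Gamma e^L\,d\mu$. This gives the first estimate.

The expectation in the second estimate equals $\int_\Gamma(e^L-1)(i\xi)^{-1}d\mu$. The term with $e^L$ is exponentially small. When $a=b$ the measure $\mu$ is even, so the remaining term is $\pi\mu'(0)=\frac12\br{\Pi a,a}$.
\end{proof}

\subsection{The normal operator}
A symmetric $m$-tensor $f$ defines the function $\pi_m^*f(x,v)=f_x(v,\dots,v)$ on $SM$, and $\br{\Pi_mf,f}=\br{\Pi\pi_m^*f,\pi_m^*f}$. This number is nonnegative. It vanishes exactly when $\pi_m^*f$ is a constant plus a smooth coboundary \cite{Gui17,GKL22}. The injectivity theorems for the X-ray transform therefore give the following.

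\begin{lemma}[\cite{DS03,CS98,PSU14}]\label{lem:inj}
Let $g$ be Anosov and $\br{\Pi_mf,f}=0$. If $m=0$, then $f$ is constant. If $m=1$, then $f$ is exact. If $m=2$, and $n=2$ or $g$ is nonpositively curved, then $f$ is a constant multiple of $g$ plus a Lie derivative of $g$.
\end{lemma}

\subsection{Adiabatic coordinates}
From now on we write
\[
k=3-m\in\{1,2,3\},\qquad\text{so that}\qquad 5-2m=2k-1 .
\]

\begin{lemma}\label{lem:coordinates}
For large $r$ there are coordinates $(r,z)$ on $T^*M$, periodic in $t$, with $z$ in a closed connected manifold $(\cN,\nu)$, in which Hamilton's equations read
\[
\dot z=r\,Y(t,1/r,z),\qquad\dot r=r^{2-k}w(t,1/r,z).
\]
The vector field $Y$ and the function $w$ are smooth up to $1/r=0$. Moreover:
\begin{enumerate}[(i)]
\item $\int_\cN w\,d\nu=0$ and $\Div_\nu Y=-r^{-n}\partial_r(r^{n+1-k}w)$.
\item The field $X_t=Y(t,0,\cdot)$ is Anosov and preserves $\nu$. Its operator $\Pi$ and the function $w_t=w(t,0,\cdot)$ satisfy $\frac12\br{\Pi w_t,w_t}=\sigma(t)$.
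\item As $r\to\infty$, the spheres of launch directions at $(t,x)$, with their uniform measures, converge smoothly and uniformly to spheres in $\cN$ that are transverse to $\R X_t\oplus E_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cN$ be the bundle of rays in $T^*M$. Describe a point by $r$ and by the ray of $p-\alpha_t$. Put $v_t=\Vol(M,g_t)^{1/n}$. By \eqref{eq:r}, the ratio $|p-\alpha_t|/r$ is a smooth function of $(t,1/r,x)$, equal to $1/v_t$ at $1/r=0$.

Since $r^n$ is a multiple of the enclosed volume, the Liouville measure is a multiple of $r^{n-1}dr\,d\nu_{t,1/r}$. Here $\nu_{t,\eps}$ is a smooth family of probability volumes on $\cN$, and $\nu_{t,0}$ is the Liouville measure of $g_t$. Moser's construction \cite{Mos65} gives a smooth family of diffeomorphisms, periodic in $t$, that carry $\nu_{t,\eps}$ to a fixed $\nu$. We let $z$ be the image of the ray.

Write $r=\mathsf r(t,H)$. Differentiating the volume of $\{H\leq E\}$ in $t$ gives $\partial_t\mathsf r=-\partial_E\mathsf r\,\br{\partial_tH}$, where the bracket is the $\nu$-average over the energy level. Hence
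\begin{gather*}
\dot r=\partial_E\mathsf r\,\big(\partial_tH-\br{\partial_tH}\big),\\
\partial_tH=-\tfrac12\partial_tg_t(\dot x,\dot x)-\partial_t\alpha_t(\dot x)+\partial_tV_t .
\end{gather*}
The function $r\,\partial_E\mathsf r$ is smooth in $(t,1/r)$ with limit $v_t^2$. So $\dot r=r^{m-1}w$, where $w$ is smooth with mean zero, and $w_t$ is $v_t^{2-m}\pi_m^*f_t$ minus its mean.

The ray follows the geodesic flow of $g_t$ at speed $|p-\alpha_t|$, up to terms that are smooth in $(t,1/r)$. Moser's diffeomorphisms add terms of the same kind. So $Y$ is smooth, and $X_t$ is conjugate to $v_t^{-1}$ times the geodesic vector field. Dividing a vector field by $v_t$ multiplies $\Pi$ by $v_t$, which proves (ii). The divergence identity in (i) is the invariance of $r^{n-1}dr\,d\nu$. Finally, (iii) is the transversality of the vertical.
\end{proof}

In the fast time $ds=r\,dt$, the motion is generated by
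\begin{equation}\label{eq:F}
F=Y+r^{-1}\partial_t+r^{1-k}w\,\partial_r .
\end{equation}

\section{Standard Pairs for Forced Flows}\label{sec:pairs}

In this section we follow a sphere of launch directions under small perturbations of the frozen flows. Let $\cM=\T\times\R\times\cN$, with coordinates $(t,u,z)$ and a product metric. Later, $u$ will be a multiple of $r$. Let $X$ be the vector field on $\cM$ that equals $X_t$ on each copy of $\cN$, and let $\varphi_s$ be its flow. We write $\bar\psi(t,u)=\int_\cN\psi\,d\nu$. All $C^j$ norms are uniform norms.

Let $(\partial_tX)^u$ be the unstable component of $\partial_tX$, and put
\[
e_t=\partial_t-\int_0^\infty d\varphi_{-s}\big((\partial_tX)^u\circ\varphi_s\big)\,ds .
\]
By variation of constants, $E_{cs}=E_s\oplus\R X\oplus\R e_t\oplus\R\partial_u$ is a continuous invariant complement of $E_u$ in $T\cM$, and
\begin{equation}\label{eq:center}
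\|d\varphi_s|_{E_{cs}}\|\leq C(1+s),\qquad s\geq0 .
\end{equation}
Let $\mathcal C$ be the set of graphs of linear maps $E_u\to E_{cs}$ of norm at most $\Lambda$. By Lemma~\ref{lem:coordinates}(iii), we can fix $\Lambda$ so that all launch spheres with large $r$ are tangent to $\mathcal C$.

\begin{defin}
A \emph{pair} is a closed $(n-1)$-manifold immersed in $\cM$ with tangent planes in $\mathcal C$, together with a smooth positive probability density. We write $\ell(\psi)$ for the integral of $\psi$ over the pair $\ell$.

Around any of its points, take exponential coordinates $(x,y)\in E_u\oplus E_{cs}$ centred at that point. The pair is then locally a graph $y=G(x)$ with density $e^{h(x)}dx$. It is \emph{$K$-standard} if, at every point, the derivatives of $G$ of orders $2$ to $5$ and those of $h$ of orders $1$ to $4$ at $x=0$ are bounded by $K$.
\end{defin}

The launch spheres with large $r$ are $K$-standard for a fixed $K$. The maps $u\mapsto\vartheta u$ with $0<\vartheta\leq1$ preserve $K$-standard pairs, because they only shrink one component of $G$.

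A \emph{$\rho$-step} is a diffeomorphism $\Phi$ of $\cM$ within $C^5$-distance $\rho$ of $\varphi_s$, for some $s\in[s_0,4s_0]$. Write $\Phi=(\Phi^1,\Phi^2)$ in the coordinates centred at a point and at its image, and put $\xi(x)=\Phi^1(x,G(x))$. The image pair is given by
\begin{equation}\label{eq:graph}
\tilde G\circ\xi=\Phi^2(x,G(x)),\qquad\tilde h\circ\xi=h-\log|\det d\xi| .
\end{equation}
Let $Q=\partial_y\Phi^2-d\tilde G\,\partial_y\Phi^1$ at the origin. This is the map induced by $d\Phi$ on the normal spaces of the two pairs. For $\Phi=\varphi_s$ we have $d\xi=d\varphi_s|_{E_u}$ and $Q=d\varphi_s|_{E_{cs}}$. By \eqref{eq:center}, we can fix $s_0$ large and then $\rho_0$ small so that every $\rho_0$-step preserves $\mathcal C$ and satisfies
\begin{equation}\label{eq:domination}
(1+\|Q\|)\,\|d\xi^{-1}\|\leq\tfrac12 .
\end{equation}

\begin{lemma}\label{lem:invariance}
For each $K$ there is $K'$ with the following property. Start from a $K$-standard pair and apply any number of $\rho_0$-steps. Before the first step and after each one, multiply the density by a weight $e^{-q}$ with $\|dq\|_{C^3}\leq K$ and renormalize. The result is $K'$-standard.
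\end{lemma}

\begin{proof}
Differentiate \eqref{eq:graph} at the origin. For $a\geq2$ we get
\[
\partial^a\tilde G=Q\,\partial^aG\circ(d\xi^{-1})^{\otimes a}+\text{a polynomial in the lower derivatives of }G,
\]
with bounded coefficients. For $a\geq1$, the derivative $\partial^a\tilde h$ equals $\partial^ah\circ(d\xi^{-1})^{\otimes a}$ plus a polynomial in the lower nonzero-order derivatives of $h$ and in the derivatives of $G$ up to order $a+1$. A weight adds a further term of the latter kind. By \eqref{eq:domination}, the leading term is contracted by $1/2$ in each recursion. Induction on $a$ gives bounds independent of the number of steps.
\end{proof}

Individual orbits depend on a perturbation with exponential sensitivity. Averages over a pair do not.

\begin{lemma}\label{lem:smooth}
For each $\eta>0$ there is $\rho_\eta\in(0,\rho_0]$ with the following property. Let $\Phi_1^p,\dots,\Phi_L^p$ be $\rho_\eta$-steps depending smoothly on $p$ in an open subset of $\R^d$. Suppose that their joint derivatives of orders $1$ to $5$ are bounded by $K$. Then, for every $K$-standard pair $\ell$ and $|b|\leq4$,
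\[
\big|\partial_p^b\,\ell(\psi\circ\Phi^p_L\circ\dots\circ\Phi^p_1)\big|\leq C(K,\eta,d)\,e^{\eta L}\|\psi\|_{C^4}.
\]
\end{lemma}

\begin{proof}
Let $\eta'>0$. For unperturbed steps, a product of $j$ consecutive maps $Q$ has norm at most $C(1+j)$, by \eqref{eq:center}. Choose a block length $j_0$ for which this is less than $e^{\eta'j_0}$. By continuity, the latter bound persists for $\rho$-steps when $\rho$ is small. Hence every product of $j$ consecutive maps $Q$ has norm at most $Ce^{\eta'j}$.

Fix $p_0$, and use the coordinates centred along an orbit for the parameter $p_0$. For $p$ near $p_0$, the successive pairs are described by functions $G(x,p)$ and $h(x,p)$ that satisfy \eqref{eq:graph}. Order the derivatives $\partial_x^a\partial_p^b$ first by $|a|+|b|$ and then by $|b|$. Differentiating \eqref{eq:graph} at $(0,p_0)$, for $b\neq0$, gives
\[
\partial_x^a\partial_p^b\tilde G=Q\,\partial_x^a\partial_p^bG\circ(d\xi^{-1})^{\otimes|a|}+\text{a polynomial in the earlier derivatives of }G .
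\]
Likewise, $\partial_x^a\partial_p^b\tilde h$ equals $\partial_x^a\partial_p^bh\circ(d\xi^{-1})^{\otimes|a|}$ plus a polynomial in the earlier nonzero-order derivatives of $h$ and in the derivatives of $G$ of order at most $|a|+|b|+1$.

The derivatives with $b=0$ are bounded by Lemma~\ref{lem:invariance}, and the others vanish initially. By induction, after $L$ steps the derivatives of $G$ of orders $1$ to $5$ and of $h$ of orders $1$ to $4$ are $O(e^{N_1\eta'L})$, where $N_1$ is an absolute constant. A uniformly smooth change of chart preserves this conclusion, with a larger $N_1$.

Now take a uniform partition of unity $(\phi_i)$ on $\cM$, subordinate to small charts in which all planes of $\mathcal C$ are uniformly graphs over the first coordinates. The quantity to be estimated is the $p$-derivative of a sum, over charts and sheets, of the integrals
\[
\int(\phi_i\psi)(x,G(x,p))\,e^{h(x,p)}\,dx .
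\]
There are no boundary terms, since the pair is closed. Differentiate under the integral and use that the total mass is $1$. This gives the bound $Ce^{4N_1\eta'L}\|\psi\|_{C^4}$. Take $\eta'=\eta/(4N_1)$.
\end{proof}

Let $\cP_0\psi=\E\,\psi\circ\varphi_S$.

\begin{lemma}\label{lem:equidistribution}
There is $\theta\in(0,\theta_1]$, independent of $K$, such that every $K$-standard pair satisfies
\[
|\ell(\cP_0^L\psi)-\ell(\bar\psi)|\leq C_Ke^{-\theta L}\|\psi\|_{C^N}.
\]
\end{lemma}

\begin{proof}
Since $\cP_0\bar\psi=\bar\psi$, we may assume that $\bar\psi=0$, $\|\psi\|_{C^N}\leq1$ and $L\geq1$. Put $\Psi=\cP_0^L\psi$. Let $Z_1,\dots,Z_d$ be vector fields that span $T\cN$ everywhere, and let $\Theta_p$ be the time-one map of $\sum p_iZ_i$.

Absorb $\Theta_p$ into the first step. For small $p$, Lemma~\ref{lem:smooth} gives
\[
|\ell(\Psi\circ\Theta_p)-\ell(\Psi)|\leq C|p|e^{\eta L}.
\]
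Now average $p$ against a smooth bump of width $\rho$. Since $p\mapsto\Theta_p(z)$ is a submersion, the law of $\Theta_p(z)$ has a density on $\cN$ of $C^N$ norm $O(\rho^{-N-d})$. By Lemma~\ref{lem:mixing}, the average of $\Psi\circ\Theta_p$ is therefore $O(\rho^{-N-d}e^{-\theta_1L})$ at every point. Thus
\[
|\ell(\Psi)|\leq C\rho e^{\eta L}+C\rho^{-N-d}e^{-\theta_1L}.
\]
Take $\theta=\eta=\theta_1/(2N+2d+1)$, and let $\rho$ be a small multiple of $e^{-2\eta L}$.
\end{proof}

\section{The Normal Operator as a Diffusion Coefficient}\label{sec:diffusion}

In this section we compute the mean displacement of $r$ when $r\asymp1/\eps$, and prove Theorem~\ref{thm:diffusion}. We put $u=\eps r$ and $\delta=\eps^k$. Constants are uniform for small $\eps$.

\subsection{The system at a fixed scale}
Fix a cutoff $\zeta\in C_c^\infty(0,\infty)$. Fix also a smooth function $\tau>0$ on $\R$ that equals $1/u$ on $\supp\zeta$ and is constant outside a compact set. On $\cN$, let $\Delta=\Div_\nu\nabla$, and let $\mathsf L=\mathrm{Id}-\nabla\Delta^{-1}\Div_\nu$ be the projection on divergence-free vector fields. Evaluating $Y$ and $w$ at $(t,\eps/u,z)$, define
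\begin{gather*}
W=\zeta u^{1-k}w,\qquad A=\tau\partial_t+\zeta\,\eps^{-1}(\mathsf LY-X),\\
B=W\partial_u-\nabla\Delta^{-1}\big(u^{-n}\partial_u(u^nW)\big).
\end{gather*}
Here $B$ is well defined because $\overline W=0$. Since $\mathsf LX=X$, the vector fields $A$ and $B$ are bounded in every $C^j$, uniformly in $\eps$. By Lemma~\ref{lem:coordinates}(i),
\[
F_\eps=X+\eps A+\delta B
\]
coincides with the field $F$ of \eqref{eq:F} in the interior of $\{\zeta=1\}$.

Let $\cP_{a,b}\psi$ be the expectation of $\psi$ composed with the time-$S$ map of $X+aA+bB$, and put $\cP=\cP_{\eps,\delta}$. In a product of such operators, the leftmost factor acts first in time. We need two properties of this decomposition.

First, the flow of $X+aA$ permutes the copies of $\cN$ and preserves $\nu$ on them. Hence
\begin{equation}\label{eq:meanzero}
\bar\psi=0\quad\Longrightarrow\quad\overline{\cP_{a,0}\psi}=0 .
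\end{equation}
Second, integration by parts on $\cN$ gives
\begin{equation}\label{eq:Bmean}
\overline{B\psi}=u^{-n}\partial_u\big(u^n\,\overline{W\psi}\big).
\end{equation}

\subsection{The drift}
By Gr\"onwall's inequality there is $\Lambda_1>0$ with the following property, for $|a|,|b|\leq1$. Composition with the flow of $X+aA+bB$ for a time at most $2s_0j$ has norm $O(e^{\Lambda_1j})$ on $C^N$. The same bound holds for its first two derivatives in $(a,b)$, as operators $C^{N+2}\to C^N$.

We now choose time windows. Let
\[
L_*=\lfloor\log(1/\eps)/(8\Lambda_1)\rfloor,\qquad\gamma=\min\{1/8,\ \theta/(16\Lambda_1)\},
\]
so that $e^{\Lambda_1L_*}\leq\eps^{-1/8}$ and $e^{-\theta L_*}\leq C\eps^{2\gamma}$. Let $L_k,\dots,L_0$ be, successively, the least integers with
\begin{equation}\label{eq:windows}
\theta L_i\geq(k+1)\log(1/\eps)+\Lambda_1(L_{i+1}+\dots+L_k+L_*).
\end{equation}
Put $L'=L_0+\dots+L_k$ and $L=L'+L_*$. Then $L=O(\log(1/\eps))$, so we can fix $\eta$, independent of $\eps$, with $e^{\eta L}\leq\eps^{-\gamma}$. Lemma~\ref{lem:smooth} applies with this $\eta$ whenever $|a|,|b|\leq b_0$, for a fixed $b_0>0$.

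In the rest of this subsection, $\ell$ is a $K$-standard pair and the constants depend on $K$.

\begin{lemma}\label{lem:windows}
Let $\|\psi\|_{C^N}\leq1$.
\begin{enumerate}[(i)]
\item For $j=L'$ and $j=L$, we have $\ell(\cP^j\psi)=\ell(\bar\psi)+O(\eps^{1-\gamma})$.
\item If $\bar\psi=0$, then $\ell(\cP^{L'}\cP_{\eps,0}^{L_*}\psi)=O(\delta\eps^{\gamma/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:smooth}, replacing $\cP$ by $\cP_0$ in (i) costs $O(\eps^{1-\gamma})$. Lemma~\ref{lem:equidistribution} then proves (i).

For (ii), we first remove $B$ altogether. Consider
\[
\Psi(a_0,\dots,a_k)=\ell\big(\cP_{a_0,0}^{L_0}\cdots\cP_{a_k,0}^{L_k}\,\cP_{\eps,0}^{L_*}\psi\big).
\]
Suppose that $a_i=0$. The windows before the $i$th turn $\ell$ into an average of $K'$-standard pairs. The windows after it turn $\psi$ into a function which has mean zero on each copy of $\cN$, by \eqref{eq:meanzero}. The $C^N$ norm of this function is $O(e^{\Lambda_1(L_{i+1}+\dots+L_k+L_*)})$. Lemma~\ref{lem:equidistribution} and \eqref{eq:windows} therefore give $\Psi=O(\eps^{k+1})$.

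On the other hand, $\partial_{a_0}\cdots\partial_{a_k}\Psi=O(\eps^{-\gamma})$ by Lemma~\ref{lem:smooth}, since $k+1\leq4$. The integral of this derivative over $[0,\eps]^{k+1}$ is the alternating sum of $\Psi$ over the vertices of the cube. Every vertex but one has a zero coordinate. Hence
\begin{equation}\label{eq:noB}
\ell(\cP_{\eps,0}^L\psi)=O(\eps^{k+1-\gamma}).
\end{equation}

Next put $\Xi(b,a)=\ell(\cP_{\eps,b}^{L'}\cP_{a,0}^{L_*}\psi)$. Its second derivatives are $O(\eps^{-\gamma})$, so
\begin{equation}\label{eq:Xi}
\Xi(\delta,\eps)=\Xi(0,\eps)+\big(\Xi(\delta,0)-\Xi(0,0)\big)+O(\delta\eps^{1-\gamma}).
\end{equation}
By Lemmas~\ref{lem:invariance} and~\ref{lem:equidistribution}, $\Xi(b,0)=O(\eps^{2\gamma})$ for all $|b|\leq b_0$. Taylor's formula with increment $\eps^{3\gamma/2}$ then gives $\partial_b\Xi(b,0)=O(\eps^{\gamma/2})$ for $|b|\leq b_0/2$. So the middle term in \eqref{eq:Xi} is $O(\delta\eps^{\gamma/2})$. The first term is bounded by \eqref{eq:noB}.
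\end{proof}

For a function $\chi(u)$ put
\[
\cG\chi=u^{-n}\partial_u\big(\zeta^2u^{n+2-2k}\chi'\big),\qquad\sigma_\eps(t)=\E\int_0^{\mathsf S_{L_*}}c_{w_t,w_t}(s)\,ds .
\]
Lemmas~\ref{lem:mixing} and~\ref{lem:coordinates}(ii), together with the choice of $L_*$, give
\begin{equation}\label{eq:sigma}
\sigma_\eps=\sigma+O(\eps^{2\gamma}),\qquad\|\sigma_\eps\|_{C^N}=O(\eps^{-1/4}).
\end{equation}
In particular, $\sigma$ is continuous.

\begin{lemma}\label{lem:drift}
If $\|\chi'\|_{C^{N+2}}\leq1$, then $\ell(\cP^L(W\chi'))=\delta\,\ell(\sigma_\eps\cG\chi)+O(\delta\eps^{\gamma/2})$.
\end{lemma}

\begin{proof}
Let $\psi=W\chi'$ and $\psi_1=(\cP^{L_*}-\cP_{\eps,0}^{L_*})\psi$. Then $\bar\psi=0$ and $\|\psi_1\|_{C^N}=O(\delta\eps^{-1/8})$. The two parts of Lemma~\ref{lem:windows} give
\[
\ell(\cP^L\psi)=\ell(\cP^{L'}\psi_1)+O(\delta\eps^{\gamma/2})=\ell(\bar\psi_1)+O(\delta\eps^{\gamma/2}).
\]
Expanding at $a=b=0$, we have uniformly on $\cM$
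\[
\psi_1=\delta\,\E\int_0^{\mathsf S_{L_*}}\big(B(\psi\circ\varphi_s)\big)\circ\varphi_{\mathsf S_{L_*}-s}\,ds+O(\delta\eps^{7/8}).
\]
The flow $\varphi_s$ preserves $\nu$. So \eqref{eq:Bmean} gives
\[
\bar\psi_1=\delta\,u^{-n}\partial_u\Big(u^n\chi'\,\E\int_0^{\mathsf S_{L_*}}\overline{W\cdot(W\circ\varphi_s)}\,ds\Big)+O(\delta\eps^{7/8}).
\]
The flow $\varphi_s$ does not depend on $u$, and $W=\zeta u^{1-k}w_t+O(\eps)$ in $C^1$. Hence the main term equals $\delta\sigma_\eps\cG\chi+O(\delta\eps L_*)$.
\end{proof}

We now average in $t$, and absorb the delay $L$ into the test function.

\begin{prop}\label{prop:corrector}
Let $c=\gamma/2$ and $\|\chi'\|_{C^{N+2}}\leq1$. There is a function $\tilde\chi$ on $\cM$ with $|\tilde\chi-\chi|\leq C\eps^{1/2}$, equal to $\chi$ outside the $\eps^{1/2}$-neighbourhood of $\supp\chi'$, such that every $K$-standard pair satisfies
\[
\ell(\cP\tilde\chi-\tilde\chi)=\bar SD\,\eps^{2k}\,\ell(\cG\chi)+O_K(\eps^{2k+c}).
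\]
\end{prop}

\begin{proof}
Let $D_\eps=\int_0^1\sigma_\eps\,dt$, and let $J(t)=\int_0^t(\sigma_\eps-D_\eps)$, which is periodic. Put
\[
\chi_\eps=\chi-\delta^2\eps^{-1}J\,\cG\chi/\tau,\qquad\tilde\chi=\cP^{L+1}\chi_\eps .
\]
The first two claims hold because $\delta^2\eps^{-1}\leq\eps$, and because $u$ moves by $O(\delta L)$ in $L+1$ steps. We have
\[
F_\eps\chi_\eps=\delta W\chi'-\delta^2(\sigma_\eps-D_\eps)\cG\chi-\delta^3\eps^{-1}JW\partial_u(\cG\chi/\tau).
\]
Apply $\ell\circ\cP^L$ to the three terms. The first is given by Lemma~\ref{lem:drift}. The second depends only on $(t,u)$, which move by $O(\eps L)$. By \eqref{eq:sigma}, $\cP^L$ changes it by $O(\delta^2\eps^{3/4}L)$. The third has mean zero on each copy of $\cN$. By Lemma~\ref{lem:windows}(i), it contributes $O(\delta^3\eps^{-1/4-\gamma})$. Since $D_\eps=D+O(\eps^{2\gamma})$, we obtain
\begin{equation}\label{eq:generator}
\ell(\cP^LF_\eps\chi_\eps)=\delta^2D\,\ell(\cG\chi)+O(\delta^2\eps^c).
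\end{equation}

Finally, if $\Phi_s$ is the flow of $F_\eps$, then
\[
\cP\tilde\chi-\tilde\chi=\E\int_0^{S}(\cP^LF_\eps\chi_\eps)\circ\Phi_{s+S_1}\,ds .
\]
Each $\Phi_{s+S_1}$ is a $\rho_0$-step and moves $u$ by $O(\delta)$. Apply \eqref{eq:generator} to the images of $\ell$ under these maps.
\end{proof}

\subsection{The diffusion limit}
An exact observation of the past of $r$ would destroy the regularity of a pair. We therefore observe it with noise.

\begin{proof}[Proof of Theorem~\ref{thm:diffusion}]
Take $\zeta=1$ near $[u_-,u_+]$. Let $Z_j\in\cM$ be the position under the flow of $F_\eps$ at the fast time $\mathsf S_j$, and let $u_j=\eps r_j$ be its $u$-coordinate. Put $\hat r_j=r_j+\mathsf n_j$ and $\hat u_j=\eps\hat r_j$. Here the $\mathsf n_j$ are independent, with density proportional to $e^{-\sqrt{1+y^2}}$. Let $\mathcal F_j$ be generated by $S_1,\dots,S_j$ and $\hat r_0,\dots,\hat r_j$, and let $\ell_j$ be the conditional law of $Z_j$ given $\mathcal F_j$.

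By Bayes' formula, $\ell_j$ is obtained from the launch sphere by alternating steps with the weights $e^{-\sqrt{1+(\hat r_i-r)^2}}$. Fix a small $\eps_0$, and use $\eps_0r$ as the real coordinate of $\cM$. In this coordinate $F_\eps$ is $O(\eps_0)$-close to $X$, and the logarithms of the weights have bounded derivatives. By Lemma~\ref{lem:invariance}, $\ell_j$ is $K$-standard for a fixed $K$. It remains so in the coordinate $u=\eps r$.

For $\chi\in C_c^\infty(\R)$, the process
\[
\ell_j(\tilde\chi)-\sum_{i<j}\ell_i(\cP\tilde\chi-\tilde\chi)
\]
is an $\mathcal F_j$-martingale. For fixed $T$, the variable $\max_{j\leq T\delta^{-2}}|\hat u_j-u_j|$ tends to $0$ in $L^2$. By Doob's inequality, so does $\max_{j\leq T\delta^{-2}}\ell_j(|u-\hat u_j|)$. Proposition~\ref{prop:corrector} now gives
\[
\ell_j(\tilde\chi)=\chi(\hat u_j)+o(1),\qquad\delta^{-2}\ell_j(\cP\tilde\chi-\tilde\chi)=\bar SD\,\cG\chi(\hat u_j)+o(1).
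\]
The errors are bounded, and their maximum over $j\leq T\delta^{-2}$ tends to $0$ in $L^1$. Also, $u_j$ stays in $\supp\zeta$.

By \cite[Theorems 3.9.1 and 3.9.4]{EK86}, the processes $s\mapsto\hat u_{\lfloor s\delta^{-2}\rfloor}$ are tight. Every limit solves the martingale problem for $\bar SD\cG$. This problem is well posed, because the associated stochastic differential equation has Lipschitz coefficients.

Since $\mathsf S_j/j\to\bar S$, the coordinate $u$ at the fast time $s\delta^{-2}$ converges to the diffusion with generator $D\cG$. We have $dt=\eps\tau(u)\,ds$ and $\eps\delta^{-2}=\eps^{2m-5}$. So, on the time scale of the theorem, the limit has generator $D\tau^{-1}\cG$. On $[u_-,u_+]$ this is the stated operator, and $F_\eps=F$ there. As the limit is nondegenerate near $[u_-,u_+]$, stopping at the exit time is almost surely continuous.
\end{proof}

\section{Recurrence and Acceleration}\label{sec:accel}

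\subsection{Test functions at all scales}
Fix a smooth nondecreasing function $\varsigma$ with $\varsigma(y)=1$ for $y\leq1$ and $\varsigma(y)=y$ for $y\geq2$. Put $\br r_R=R\,\varsigma(r/R)$.

Fix a small $\eps_0$. In the coefficients of \eqref{eq:F}, replace $r$ by $\br r_{1/\eps_0}$. This gives a vector field defined for all $r\in\R$, which equals $F$ for $r\geq2/\eps_0$. In the coordinate $u=\eps_0r$ it is $O(\eps_0)$-close to $X$, so its time-$S$ maps are $\rho_0$-steps. Each step changes $r$ by a bounded amount. In this section, standard pairs refer to this coordinate and $\cP$ refers to this vector field. Put
\[
\cL=\bar SD\,r^{-n}\partial_r\big(r^{n+2-2k}\partial_r\big).
\]
With $y=\log r$, this reads
\begin{equation}\label{eq:Ly}
\cL=\bar SD\,r^{-2k}\big(\partial_y^2+(n+1-2k)\partial_y\big).
\end{equation}

\begin{lemma}\label{lem:global}
There are $c\in(0,1/2]$ and $R_0$ with the following property. Let $R\geq R_0$ and $\beta\in\R$. Let $\chi(r)$ be constant for $r\leq R$, with $|r^a\chi^{(a)}|\leq C_0r^\beta$ for $1\leq a\leq N+3$. Then there is a function $\tilde\chi$ with $|\tilde\chi-\chi|\leq C\br r_R^{\beta-c}$ such that every $K$-standard pair satisfies
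\[
|\ell(\cP\tilde\chi-\tilde\chi-\cL\chi)|\leq C\,\ell\big(\br r_R^{\beta-2k-c}\big).
\]
The constant $C$ depends on $K$, $\beta$ and $C_0$, but not on $R$.
\end{lemma}

\begin{proof}
Use a dyadic partition of unity to write $\chi'=\sum\chi_i'$, where $\chi_i'$ is supported in $[2^{i-1},2^{i+1}]$ and $2^i\geq R/2$. Apply Proposition~\ref{prop:corrector} to $\chi_i$, with $\eps=2^{-i}$ and $\zeta=1$ near $[1/4,4]$. Put $\tilde\chi=\chi+\sum(\tilde\chi_i-\chi_i)$. The sum is locally finite, and the first bound follows.

The function $e_i=\cP\tilde\chi_i-\tilde\chi_i-\cL\chi_i$ is supported where $2^{i-2}\leq r\leq2^{i+2}$. It is the same whether computed with $F_\eps$ or with the present vector field. Choose a positive weight $\omega^{(i)}(r)$ that equals $1$ on this interval, whose logarithm has uniformly bounded derivatives, and with
\[
\omega^{(i)}\asymp\min\big(2^{-i}\br r_R,\ 2^i/\br r_R\big)^{|\beta|+2k+1}.
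\]
The normalized pair $\omega^{(i)}\ell/\ell(\omega^{(i)})$ is standard, uniformly in $i$, and remains so in the coordinate $2^{-i}r$. Proposition~\ref{prop:corrector} gives
\[
|\ell(e_i)|=|\ell(\omega^{(i)}e_i)|\leq C2^{i(\beta-2k-c)}\ell(\omega^{(i)}).
\]
Summing over $i$ proves the lemma.
\end{proof}

Start from a launch sphere with large $r=r_0$. Let $Z_j$ be the position at the fast time $\mathsf S_j$, and let $r_j$ be its $r$-coordinate. We replace stopping times by smooth killing. Fix a smooth function $q\colon\R\to[0,1]$ with $q=1$ on $(-\infty,3]$ and $q=0$ on $[4,\infty)$. Given levels $R_i\geq R_0$, put
\[
\omega_{-1}=1,\qquad\omega_j=\exp\Big(-\sum_{i\leq j}q(r_i/R_i)\Big),\qquad d_j=\omega_{j-1}-\omega_j .
\]
By Lemma~\ref{lem:invariance}, the law of $Z_j$ weighted by $\omega_j$ is a mixture of $K$-standard pairs, with $K$ independent of $j$ and of the levels. Therefore Lemma~\ref{lem:global} shows that $\mu_j=\E[\omega_{j-1}\tilde\chi(Z_j)]$ satisfies
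\begin{equation}\label{eq:dynkin}
\mu_{j+1}-\mu_j\leq\E\Big[\omega_j\big(\cL\chi(r_j)+C\br{r_j}_R^{\beta-2k-c}\big)\Big]-\E[d_j\tilde\chi(Z_j)].
\end{equation}
The same inequality holds without killing, that is, with $\omega_j=1$ and $d_j=0$. For the test functions used below, $\frac12\chi\leq\tilde\chi\leq2\chi$ when $R$ is large. We will also use that $d_j\geq\omega_j$ when $r_j\leq3R_j$.

Let $\Omega_R$ be the event that $r_j\geq4R$ for all $j$. For large $R$, on this event the orbit is a true orbit of \eqref{eq:H}. If all levels equal $R$, then $\omega_j=1$ on $\Omega_R$.

\subsection{Recurrence}

\begin{prop}\label{prop:recurrent}
If $n\leq2k-1$ and $R$ is large, then $\PP(\Omega_R)=0$ for every launch sphere.
\end{prop}

\begin{proof}
Take $\chi=(\log\br r_R)^{1/2}$, $\beta=0$, and all levels equal to $R$. Let
\[
\phi(r)=\br r_R^{-2k}(\log\br r_R)^{-3/2}.
\]
Since $n+1-2k\leq0$, formula \eqref{eq:Ly} gives, for large $R$ and some $c_1>0$,
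\[
\cL\chi+C\br r_R^{-2k-c}\leq-c_1\phi+\tfrac14\chi\,\mathbf 1_{r\leq2R}.
\]
In \eqref{eq:dynkin}, the killing term absorbs the last term here. So $\mu_{j+1}-\mu_j\leq-c_1\E[\omega_j\phi(r_j)]$.

It follows that $\sum_j\E[\omega_j\phi(r_j)]<\infty$. Hence $r_j\to\infty$ almost surely on $\Omega_R$. It also follows that $\E[\mathbf 1_{\Omega_R}\chi(r_j)]\leq2\mu_0$ for all $j$. By Fatou's lemma, $\PP(\Omega_R)=0$.
\end{proof}

\subsection{Acceleration}

\begin{prop}\label{prop:transient}
Let $0<\kappa<n+1-2k$, and let $R$ be large depending on $\kappa$. Then, for every launch sphere,
\[
\PP(r_j\leq3R\text{ for some }j)\leq C(R/r_0)^\kappa,
\]
and $\log r_j/\log j\to1/(2k)$ almost surely on $\Omega_R$.
\end{prop}

\begin{proof}
\emph{The probability of return.} Take $\chi=\br r_R^{-\kappa}$, $\beta=-\kappa$, and all levels equal to $R$. By \eqref{eq:Ly}, for large $R$,
\[
\cL\chi+C\br r_R^{-\kappa-2k-c}\leq-c_1\chi^{1+2k/\kappa}+\tfrac14\chi\,\mathbf 1_{r\leq2R}.
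\]
So \eqref{eq:dynkin} gives
\begin{equation}\label{eq:super}
\mu_{j+1}-\mu_j\leq-c_1\E\big[\omega_j\chi(r_j)^{1+2k/\kappa}\big]-\tfrac14\E[d_j\chi(r_j)].
\end{equation}
Whenever $d_j\neq0$ we have $\chi(r_j)\geq(4R)^{-\kappa}$. Summing \eqref{eq:super} over $j\geq j_0$ therefore gives
\begin{equation}\label{eq:killed}
\E[\omega_{j_0-1}-\omega_\infty]\leq4(4R)^\kappa\mu_{j_0}.
\end{equation}
If some $r_j\leq3R$, then $\omega_\infty\leq e^{-1}$. Taking $j_0=0$ proves the first claim.

\emph{The lower bound.} We have $e^{-1}\omega_{j-1}\leq\omega_j\leq1$. By Jensen's inequality, \eqref{eq:super} implies $\mu_{j+1}\leq\mu_j-c_2\mu_j^{1+2k/\kappa}$. Hence $\mu_j=O(j^{-\kappa/(2k)})$.

Fix $0<a<1/(2k)$ and a large $j_0$, and put $R'=j_0^a$. Use the level $R$ before the step $j_0$, and the level $R'$ from then on. The inequalities \eqref{eq:super} and \eqref{eq:killed} hold for $j\geq j_0$, with $R'$ in place of $R$. Since $\br r_{R'}^{-\kappa}\leq C\br r_R^{-\kappa}$, they yield
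\[
\PP\big(\Omega_R\cap\{r_j\leq3j_0^a\text{ for some }j\geq j_0\}\big)=O\big(j_0^{\kappa(a-1/(2k))}\big).
\]
This is summable as $j_0$ runs through the powers of $2$. By the Borel--Cantelli lemma, $\liminf\log r_j/\log j\geq a$ almost surely on $\Omega_R$.

\emph{The upper bound.} Let $p\geq1$, and apply \eqref{eq:dynkin} without killing to $\chi=\br r_{R''}^{2kp}$, where $R''$ is large depending on $p$. By H\"older's inequality, $\mu_{j+1}\leq\mu_j+C\mu_j^{1-1/p}$. So $\mu_j=O(j^p)$. For $a>1/(2k)$ we get $\PP(r_j>j^a)=O(j^{p(1-2ka)})$, which is summable when $p$ is large. Hence $\limsup\log r_j/\log j\leq1/(2k)$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $R$ as in Proposition~\ref{prop:recurrent} if $n\leq2k-1$, and as in Proposition~\ref{prop:transient} with $\kappa=1/2$ otherwise. Choose $E_0$ so that $H\geq E_0$ implies $r\geq4R$.

An orbit with $\liminf H>E_0$ has $r\geq4R$ after some integer time $t_0$. At the time $t_0$, the Liouville measure is an average of the uniform measures on the launch spheres. Moreover, the flow preserves null sets. So Proposition~\ref{prop:recurrent} and Fubini's theorem prove (a).

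Now let $n>2k-1$. Almost surely on $\Omega_R$ we have $r_j=j^{1/(2k)+o(1)}$. The real time elapsed after $j$ steps is then comparable to
\[
\sum_{i<j}r_i^{-1}=j^{1-1/(2k)+o(1)}.
\]
As $r$ changes by a bounded amount in each step, we get $r(t)=t^{1/(2k-1)+o(1)}$. This is \eqref{eq:rate}, because $H\asymp r^2$. Since \eqref{eq:rate} does not involve the auxiliary times $S_j$, the dichotomy in (b) follows as in (a).

For the last claim, apply the first estimate of Proposition~\ref{prop:transient} with the given $\kappa$, at a fixed level larger than $2R$. It gives $\PP(\Omega_R)\geq1-Cr_0^{-\kappa}$. Finally, $r_0\asymp E^{1/2}$ and $n+1-2k=n-5+2m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The function $\sigma$ is continuous and nonnegative. In each case Lemma~\ref{lem:inj} shows that it is positive somewhere, so $D>0$. If $n\leq5-2m$, then $\mathcal E$ is null by Theorem~\ref{thm:main}(a). Otherwise, by Theorem~\ref{thm:main}(b), $\mathcal E$ contains at least half of every launch sphere of large energy, and so has infinite measure.
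\end{proof}

\end{document}
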